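\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\OS}{\textsc{Online-Sorting}}

\title{Tight Bounds for Online Sorting and Translational Packing\\ of Convex Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online sorting, $n$ reals from $[0,1]$ must be placed on arrival in an array of $\gamma n$ cells, and the cost is the sum of the differences between consecutive reals. Aamand, Abrahamsen, Beretta and Kleist [SODA 2023] proved that the competitive ratio $\Delta$ satisfies $\gamma\Delta=\Omega(\log n/\log\log n)$. We improve this to $\gamma\Delta=\Omega(\log^2 n)$, which matches an algorithm of Azar, Panigrahi and Vardi [SODA 2026]. More generally, we determine the optimal deterministic competitive ratio, up to a constant factor, for every array size.

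We also settle the geometric problem for which online sorting was introduced. The optimal deterministic competitive ratio for translational strip packing of $n$ convex polygons is $\Theta(\log^2 n/\log\log n)$. The previous bounds were $\Omega(\sqrt{\log n/\log\log n})$ and $O(\log^2 n)$. Tight bounds for perimeter packing and for bin packing of small pieces follow.
\end{abstract}

\section{Introduction}

A workshop that cuts parts from a roll of patterned material often has to make each cut before the next order is known, and the pattern forbids turning the parts. For rectangular parts, this costs only a constant factor in material~\cite{BS}. Aamand, Abrahamsen, Beretta and Kleist~\cite{AABK} discovered that for convex polygons the loss is unbounded. Thin pieces fit together only if their slopes are similar, so a good packing has to keep the slopes nearly sorted.

They isolated this difficulty in the problem $\OS[\gamma,n]$. Here $n$ reals from $[0,1]$ arrive one at a time, and each is put irrevocably in an empty cell of an array of size $\lfloor\gamma n\rfloor$. If the final array reads $x_1,\dots,x_n$ from left to right, the cost is $\sum_{i=0}^n|x_{i+1}-x_i|$, where $x_0=0$ and $x_{n+1}=1$. The offline optimum is $1$. The main theorem of~\cite{AABK} says that a $\Delta$-competitive algorithm has $\gamma\Delta=\Omega(\log n/\log\log n)$. The best known algorithms have $\gamma\Delta=O(\log^2n)$~\cite{APV}. We close the gap, for all sizes of the array.

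\begin{theorem}\label{thm:sort}
The optimal competitive ratio of a deterministic algorithm for $\OS[1+\eps,n]$ is
\[
\Theta\Bigl(1+\frac{\log^2(2+\eps^2n)}{\eps}\Bigr)\quad\text{if }\eps\ge n^{-1/2},
\qquad\text{and}\qquad \Theta(\sqrt n)\quad\text{if }0\le\eps\le n^{-1/2}.
\]
In particular, every $\Delta$-competitive algorithm for $\OS[\gamma,n]$ has $\gamma\Delta=\Omega(\log^2n)$.
\end{theorem}

The main contribution is the lower bound. The upper bound is new only for $\eps=n^{-1/2+o(1)}$.

In the packing problems, convex polygons arrive online and must be translated to positions with disjoint interiors. In \textsc{Strip-Packing} we minimize the used length of the strip $[0,\infty)\times[0,1]$, in \textsc{Bin-Packing} the number of unit squares, and in \textsc{Perimeter-Packing} the perimeter of the bounding box. The reduction of~\cite{AABK} turns Theorem~\ref{thm:sort} into a lower bound of $\Omega(\log n)$ for \textsc{Strip-Packing}. The true ratio is larger, and it lies just below the $O(\log^2n)$ bound of~\cite{AABKKT}.

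\begin{theorem}\label{thm:pack}
Let $L=L(n):=\log^2n/\log\log n$, where $n$ is the number of pieces. For deterministic algorithms the following holds.
\begin{enumerate}[(a)]
\item The optimal competitive ratio for \textsc{Strip-Packing} is $\Theta(L)$.
\item For every fixed $\delta\in(0,1)$, the optimal competitive ratio for \textsc{Bin-Packing} of pieces of diameter at most $\delta$ is $\Theta(L)$.
\item The optimal competitive ratio for \textsc{Perimeter-Packing} is $\Theta(\sqrt L)$.
\item Every algorithm for packing into one unit square fails on some stream of $n$ pieces of diameter $O(1/\sqrt L)$ and total area $O(1/L)$.
\end{enumerate}
The lower bounds hold even if $n$ is known and the pieces are parallelograms of diameter at most any fixed $\delta>0$. The algorithms do not need to know $n$.
\end{theorem}

Our adversaries are adaptive. Whether randomization helps against an oblivious adversary remains open.

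\subsection{Making all scales pay at once}

The adversary of~\cite{AABK} works at one scale of values at a time. To gain a second logarithm, we make each real expensive at a constant fraction of all scales.

We extrapolate from the occupied cells to predict a value for every empty cell. This turns the free space into a measure on the line of values. The adversary descends through nested intervals in which this measure has low density, and presents a real from the innermost one. Each real consumes free space in all these intervals. The density cannot drop below zero, so at most scales the algorithm must replace what is consumed. To do so it has to invalidate our predictions. A path of small variation is nearly straight at most places and scales, so this is expensive, unless much space is wasted.

We capture the argument in a single game, and obtain all lower bounds by playing it, either once or recursively.

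\subsection{Relation to previous work}

\paragraph{Sorting.}
For $\gamma=1$ the optimal ratio is $\Theta(\sqrt n)$~\cite{AABK}, even with randomization~\cite{ABBKK}. For constant $\gamma>1$, the subpolynomial upper bound of~\cite{AABK} was improved to $(\log n)^{O(\log\log n)}$ by Nirjhor and Wein~\cite{NW}. Independently, Azar, Panigrahi and Vardi~\cite{APV} obtained the ratio $O(\log^2n/\eps)$ with $(1+\eps)n$ cells, and $O(\log^2n/\gamma)$ with $\gamma n$ cells. They later proved a lower bound for the variant in which the range of the reals is unknown~\cite{APV2}; it does not apply to reals from $[0,1]$.

\paragraph{Packing.}
The lower bounds of~\cite{AABK} are those of Theorem~\ref{thm:pack} with $\sqrt{\log n/\log\log n}$ in place of $L$. Aamand, Abrahamsen, Bartlmae, Khan, Kleist and T\'oth~\cite{AABKKT} proved the upper bounds with $\log^2n$ in place of $L$. Our algorithms build on the elementary trees of~\cite{APV} and on the reduction to rectangles in~\cite{AABKKT}.

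\paragraph{Related techniques.}
Following a nested chain of crowded intervals is the idea behind the $\Omega(\log^2n)$ lower bounds for list labeling by Dietz and Zhang~\cite{DZ} and by Bul\'anek, Kouck\'y and Saks~\cite{BKS}. That a short curve is flat at most places and scales is the principle of Jones's traveling salesman theorem~\cite{Jones}. We need only a weak form of it, which we prove.

\subsection{Structure of the paper}
Section~\ref{sec:term} fixes terminology. Section~\ref{sec:game} analyzes the game. Sections~\ref{sec:sort} and~\ref{sec:pack} prove Theorems~\ref{thm:sort} and~\ref{thm:pack}.

\section{Terminology}\label{sec:term}

Algorithms are deterministic, logarithms are binary, and $n$ is sufficiently large. We write $X\lesssim Y$ if $X=O(Y)$ with an absolute constant.

We identify the $p$th cell of an array with the interval $(p-1,p]$. A \emph{window} of size $S$, where $S$ is a power of two, is an interval $(zS,(z+1)S]$ with $z$ an integer. Its \emph{parent} is the window of size $2S$ that contains it.

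A parallelogram is \emph{horizontal} if two of its edges are. Its \emph{base} is the length of these edges, and its \emph{shear} is the horizontal displacement of the top edge relative to the bottom edge.

The lower bounds are self-contained. The upper bounds use the following known results.
\begin{enumerate}[(F1)]
\item $\OS[1,n]$ has an $18\sqrt n$-competitive algorithm~\cite{AABK}.
\item For $\gamma$ between a constant and $\Theta(\log^2n)$, $\OS[\gamma,n]$ has an $O(\log^2n/\gamma)$-competitive algorithm~\cite{APV}.
\item Every convex polygon lies in a horizontal parallelogram of the same height, at most twice the area, and at most three times the width~\cite{AABK}.
\item Axis-parallel rectangles of total area $A$, widths at most $W$ and heights at most $H$ can be packed online with perimeter $O(\sqrt A+W+H)$. (Shelf packing achieves this offline, and the algorithm of~\cite{AB} is $O(1)$-competitive.) If $H\le1$, they can be packed online in a strip of length $O(A+W)$~\cite{BS,AABKKT}.
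\end{enumerate}

\section{A game that connects sorting and packing}\label{sec:game}

The game has parameters $\lambda\in(0,1]$ and $k\in\mathbb N$. Let $b$ be the power of two in $[64/\lambda,128/\lambda)$, and let $T:=b^{2k}$. An interval $I$ is divided into $M\ge b^{k+1}$ \emph{slots} of length $\ell$, and we fix a \emph{capacity} $c\in[k,b^k]$.

A \emph{block} is an initially empty array whose size is a power of two and at most $T$. There is a finite, possibly empty, set of \emph{initial} blocks, each with a real called its \emph{anchor}. There is also an unlimited supply of \emph{fresh} blocks of size $T$. In each round the adversary names a slot. The opponent then chooses a real in that slot and puts it in an empty cell of some block. The anchor of a fresh block is the first real it receives.

The \emph{variation} of a block is the sum of the absolute differences of consecutive reals in it, plus the distance from its anchor to the first real it received. An empty block has variation $0$. After $t$ rounds, let $N$ be the total size of the initial blocks and the used fresh blocks, and let $V$ be their total variation. The \emph{load} is $N-\lambda t$. The game may stop at any time, and it must stop if the load exceeds $cM$.

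\begin{lemma}\label{lem:game}
There are an absolute constant $C$ and a strategy for the adversary with the following properties.
\begin{enumerate}[(a)]
\item If $\lambda<1$, a slot that is named has been named at most $c(1+\lambda)/(1-\lambda)$ times before.
\item If $\eta\in(0,1/2]$ and $k\ge(\eta\lambda)^{-C}$, then at all times
\[
t\le\eta(N+T)+(\eta\lambda)^{-C}\,\frac{cV}{k^2\ell}.
\]
\end{enumerate}
\end{lemma}

Thus the opponent either leaves most cells empty or incurs a large variation. Part (a) is what will allow us to nest games inside the slots.

\subsection{Predicting the empty cells}

Fix a block of size $s$, and write $x_p$ for the real in cell $p$. A window $W$ of the block is \emph{opened} when it receives its first real, say in cell $p$. At that moment we give it an affine function $g_W$ and a \emph{span}. Let $S$ be the size of $W$.
\begin{itemize}
\item If $S=1$, then $g_W$ is the line through $(p-1,x_p)$ and $(p,x_p)$, and the span is $1$.
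\item If $S\ge2$, let $q$ be a nearest occupied cell of the block with $|q-p|\ge S$. Then $g_W$ is the line through $(p,x_p)$ and $(q,x_q)$, and the span is $|q-p|$. If there is no such $q$, then $g_W\equiv x_p$ and the span is $\infty$.
\end{itemize}
Let $g_W^+$ be the function of the parent of $W$, or the constant equal to the anchor if $W$ is the whole block. Opening $W$ changes the prediction on $W$ from $g_W^+$ to $g_W$. We record the change as the signed measure $\nu_W$ on $\mathbb R$ given by
\[
\int\chi\,d\nu_W=\int_W\bigl(\chi(g_W(z))-\chi(g^+_W(z))\bigr)\,dz .
\]
Its effect over all scales is measured by
\[
\|\nu\|:=\sum_{r\in2^{\mathbb Z}}\min\Bigl\{r,\ \sup_\chi\Bigl|\int\chi\,d\nu\Bigr|\Bigr\},
\]
where the supremum is over all $(1/r)$-Lipschitz functions $\chi:\mathbb R\to[0,1]$.

\begin{lemma}\label{lem:transport}
If a block has size $s$ and variation $v$, then for every $\kappa\in(0,1]$,
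\[
\sum_{W\text{ opened}}\|\nu_W\|\lesssim\kappa s\log(2s)+s+\kappa^{-16}v .
\]
\end{lemma}

The point is that $v$ is not multiplied by the number of scales. We first prove the flatness statement responsible for this. For a polygonal path $P_0,\dots,P_m$ in the plane, the \emph{defect} of a triple $i<j<l$ is $|P_iP_j|+|P_jP_l|-|P_iP_l|$.

\begin{lemma}\label{lem:flat}
Suppose that the path has length $|P_0P_m|+X$. There are sets $Z_\tau\subseteq\{1,\dots,m-1\}$, for $\tau>0$, such that every triple $i<j<l$ of defect more than $3\tau$ has an element of $Z_\tau$ strictly between $i$ and $l$, and such that $\sum_{h\in\mathbb Z}2^h\tau|Z_{2^h\tau}|\le2X$ for every $\tau$.
\end{lemma}

\begin{proof}
Let $\operatorname{len}(Z)$ be the length of the path that keeps only $P_0$, $P_m$ and the vertices indexed by $Z$. Let $Z_\tau$ maximize $\operatorname{len}(Z)-\tau|Z|$, and let $F(\tau)$ be the maximum. If no element of $Z_\tau$ lies strictly between $i$ and $l$, then adding $i,j,l$ increases the length by at least the defect. So the defect is at most $3\tau$. Moreover, $F(\tau/2)-F(\tau)\ge\tau|Z_\tau|/2$, and all values of $F$ lie in an interval of length $X$. Summing gives the second assertion.
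\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transport}]
We begin by bounding a single term. Let $W$ have size $S$, let $\Delta:=\sup_W|g_W-g_W^+|$, and let $\sigma$ be the larger of the absolute slopes of the two functions. We may assume $\Delta>0$. A $(1/r)$-Lipschitz $\chi$ satisfies $|\int\chi\,d\nu_W|\le S\Delta/r$. Suppose also that $|\int\chi\,d\nu_W|\le e$ for all $\chi$ with values in $[0,1]$. Summing $\min\{r,e,S\Delta/r\}$ over $r$ gives
\begin{equation}\label{eq:basic}
\|\nu_W\|\lesssim\sqrt{S\Delta}\qquad\text{and}\qquad\|\nu_W\|\lesssim e\log(2+S\Delta/e^2).
\end{equation}
We can always take $e=S$. We can also take any $e\ge2\Delta/\sigma$. Indeed, $\nu_W/S$ is the difference of the uniform distributions on two intervals whose endpoints differ by at most $\Delta$, and the longer interval has length $\sigma S$.

Let $\Lambda$ be the smallest power of two that is at least $\max\{1,\sigma,\Delta/S\}$, and let $\alpha:=\Delta/(\Lambda S)\le1$. Then
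\begin{equation}\label{eq:single}
\|\nu_W\|\lesssim S\sqrt\alpha\,\log(2\Lambda).
\end{equation}
If $\Lambda=1$, this is the first bound in~\eqref{eq:basic}. If $\alpha>1/2$, use the second with $e=S$. Otherwise $\sigma>\Lambda/2$, and we use the second with $e=4\alpha S$.

Next we observe that large spans are rare. If two windows of size $S\ge2$ and span at least $D$ were opened in cells $p$ and $p'$, then $|p-p'|<S$ or $|p-p'|\ge D$. Otherwise the later one would have a smaller span. So any $D$ consecutive cells contain at most two such opening cells, and
\begin{equation}\label{eq:span}
\text{at most $2\lceil s/D\rceil$ windows of a given size $S\ge2$ have span at least $D$.}
\end{equation}

Let $\rho S$ be the larger of the spans of $W$ and its parent, with $\rho:=\infty$ for the whole block. Put $\beta:=\kappa^2\Lambda^{-1/10}$. Every opened window falls in one of four cases.

\emph{Case 1: $\rho=\infty$.} By~\eqref{eq:span} there are $O(1)$ such windows of each size. Since $\sigma\le v/S$, we have $\Delta\lesssim v$. By~\eqref{eq:basic} they contribute $\lesssim\sum_{S\le s}S\log(2+v/S)\lesssim s+v$.

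\emph{Case 2: $\alpha\le\beta^2$.} By~\eqref{eq:single}, $\|\nu_W\|\lesssim\kappa S$. The total is $\lesssim\kappa s\log(2s)$.

\emph{Case 3: $1/\beta<\rho<\infty$.} Now $\rho>\kappa^{-2}$ and $\Lambda<\rho^{10}$, so $\|\nu_W\|\lesssim S\log(2\rho)$. Finite spans are less than $s$. Hence by~\eqref{eq:span}, $O(s/(2^hS))$ windows of size $S$ have $\rho\in[2^h,2^{h+1})$. Each size contributes $\lesssim\sum_{2^{h+1}>\kappa^{-2}}(h+1)2^{-h}s\lesssim\kappa s$, and the total is again $\lesssim\kappa s\log(2s)$.

\emph{Case 4: $\alpha>\beta^2$ and $\rho\le1/\beta$.} Fix $\Lambda$, and divide all reals by $\Lambda$. Consider the path through the points $(p-1,x_p)$ and $(p,x_p)$, for the occupied cells $p$ from left to right. Its length exceeds the distance between its ends by at most $v/\Lambda$.

After the scaling, $g_W$ and $g_W^+$ have slopes in $[-1,1]$, and their largest difference on $W$ is $\alpha S$. They are defined by vertices $P,Q$ and $P',Q'$ of the path, where $P$ lies above $W$. These four vertices are within distance $O(\rho S)$ of each other. Since $P$ and $Q$ are horizontally at least $S$ apart, one of them has vertical distance at least $\alpha S/3$ from the line $P'Q'$. With $P'$ and $Q'$, which are horizontally at least $2S$ apart, it forms a triangle of area at least $\alpha S^2/3$. By Heron's formula, this triple has defect $\gtrsim(\alpha S^2)^2/(\rho S)^3\ge\beta^7S$.

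Apply Lemma~\ref{lem:flat} with $\tau$ a small constant times $\beta^7S$. Some vertex of $Z_\tau$ is within horizontal distance $O(S/\beta)$ of $W$, and each vertex is this close to $O(1/\beta)$ windows of size $S$. Summing over $S$, the windows with the given $\Lambda$ have total size
\[
\lesssim\beta^{-8}v/\Lambda=\kappa^{-16}\Lambda^{-1/5}v .
\]
By~\eqref{eq:single}, Case 4 contributes $\lesssim\kappa^{-16}v\sum_\Lambda\Lambda^{-1/5}\log(2\Lambda)\lesssim\kappa^{-16}v$.
\end{proof}

\subsection{The strategy of the adversary}

\begin{proof}[Proof of Lemma~\ref{lem:game}]
Rescale the reals so that $\ell=c/k$. Then $1\le\ell\le b^k$, and the load is at most $k|I|$ before every round.

\emph{The measure.} We maintain a nonnegative measure $\mu$ on $\mathbb R$ whose total mass is the load. At the start, each initial block contributes an atom at its anchor, with mass equal to its size. When the opponent places a real $x$, we make the following \emph{updates}.
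\begin{enumerate}[(i)]
\item If a fresh block is used for the first time, add an atom of mass $T$ at $x$.
\item For each newly opened window $W$, from largest to smallest, add $\nu_W$.
\item The new cell now contributes a unit atom at $x$. Move it to the midpoint of the named slot.
\end{enumerate}
Finally, we \emph{remove} mass $\lambda$ from this atom. So an empty cell always contributes the image of its Lebesgue measure under its current prediction, and an occupied cell contributes $1-\lambda$ at the midpoint of its slot.

\emph{Densities.} For $0\le j\le k$ let $r_j:=\ell b^j/2$. Let $\psi_j$ be the probability density of a sum of independent uniform variables on $[-r_0,r_0],\dots,[-r_j,r_j]$, and put
\[
u_j(y):=\int\psi_j(z-y)\,d\mu(z)\ge0 .
\]
For $j\ge1$, the value $u_j(y)$ is the average of $u_{j-1}$ over $[y-r_j,y+r_j]$. The function $\chi_j(z):=2r_j\psi_j(z)=\int_{z-r_j}^{z+r_j}\psi_{j-1}$ has values in $[0,1]$, is $1/(2r_{j-1})$-Lipschitz, and equals $1$ for $|z|\le r_j-2r_{j-1}$.

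\emph{Phases.} A $0$-phase at $y$ is one round, in which we name the slot containing $y$. For $j\ge1$, call $y'\in[y-r_j,y+r_j]$ \emph{inner} if $|y'-y|\le r_j-4r_{j-1}$, and \emph{outer} otherwise. A $j$-phase at $y$ records its \emph{initial value} $U:=u_j(y)$ and repeats the following steps.
\begin{itemize}
\item Choose $y'\in[y-r_j,y+r_j]$ with
\begin{equation}\label{eq:choice}
u_{j-1}(y')+4\cdot\mathbf 1[y'\text{ is outer}]\le u_j(y)+16/b .
\end{equation}
It exists by averaging, because a fraction $4/b$ of the interval is outer.
\item Run a $(j-1)$-phase at $y'$.
\item Stop if now $u_j(y)>U$, or if the $j$-phase has had at least $q_j:=64r_j/\lambda$ rounds.
\end{itemize}
By induction, a $j$-phase has at most $2q_j$ rounds. The strategy is a sequence of $k$-phases. Each starts at a point $y\in I$ at distance at least $2r_k$ from the ends of $I$, with $u_k(y)\le(1+3/b)k$. Such a point exists because $\int u_k\le k|I|$ and $4r_k\le2|I|/b$.

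\emph{Proof of (a).} Fix a round. Let $U_j$ be the initial value of the $j$-phase containing it, where $U_0$ is the value $u_0(y)$ at its $0$-phase. The stopping rule and~\eqref{eq:choice} give $U_{j-1}\le U_j+16/b$. Hence $U_0\le(1+19/b)k\le(1+\lambda)k$. Each earlier naming of the same slot contributes $(1-\lambda)/\ell$ to $U_0$. This proves (a).

\emph{Proof of (b).} For the same round put $d_j:=U_j-U_{j-1}+16/b$. Then $d_j\ge0$ and $\sum_{j=1}^kd_j\le2k$. Call the round \emph{$j$-tight} if $d_j<4$. Every round is $j$-tight for at least $k/2$ values of $j$.

Consider a $j$-phase at $y$ with initial value $U$, and let $m$ be its number of $j$-tight rounds. By~\eqref{eq:choice}, a subphase containing a $j$-tight round is located at an inner point, and $u_j(y)>U-4$ holds at its start. The midpoints of the slots named in a subphase at $y'$ are within $2r_{j-1}$ of $y'$. So the removal in a $j$-tight round lowers $2r_ju_j(y)$ by exactly $\lambda$, and no removal raises it. Let $E$ be the sum of $|\int\chi_j(z-y)\,d\nu(z)|$ over all updates $\nu$ during the phase.

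If the phase stopped because $u_j(y)>U$, then $\lambda m\le E$. Otherwise, consider the start of the last subphase containing a $j$-tight round. By then $2r_ju_j(y)$ has fallen by less than $8r_j$, so
\[
\lambda m\le E+8r_j+2\lambda q_{j-1}\le E+10r_j .
\]
If this phase is complete, it has at least $q_j$ rounds, so $10r_j$ is at most $\lambda/4$ times its number of rounds. At most one $j$-phase is incomplete. Finally, since $\lambda m\le128r_j$, both bounds on $\lambda m$ stay true when each term of $E$ is capped at $128r_j$.

Summing over all phases and all $j$, and using $r_k\le T/2$, we obtain
\[
\frac{\lambda tk}2\le\frac{\lambda tk}4+10T+\sum_{\text{updates }\nu}\ \sum_{j=1}^k\min\Bigl\{128r_j,\ \sup_y\Bigl|\int\chi_j(z-y)\,d\nu(z)\Bigr|\Bigr\}.
\]
The inner sum is $O(T)$ for an update of type (i), and at most $\sum_jr_0/(2r_{j-1})\le1$ for type (iii). Together these contribute $O(N)$. For type (ii) it is at most $128b\|\nu_W\|$, as we see by comparing level $j$ with the power of two in $(r_{j-1},2r_{j-1}]$. Apply Lemma~\ref{lem:transport} to each block. Since $b\lesssim1/\lambda$ and $\log(2T)\lesssim k/\lambda$, we get
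\[
t\lesssim\lambda^{-3}\bigl(\kappa N+(N+T)/k+\kappa^{-16}V/k\bigr).
\]
Let $\kappa$ be a small constant times $\eta\lambda^3$. Undoing the scaling replaces $V$ by $cV/(k\ell)$, and (b) follows.
\end{proof}

\section{Online sorting}\label{sec:sort}

An algorithm may ignore cells, so the optimal ratio is nonincreasing in $\eps$. It is always at least $1$. It therefore suffices to prove the lower bound of Theorem~\ref{thm:sort} in two ranges: for $\eps\le1$ with $\eps^2n$ at least a large constant, and for $1\le\eps\le\log^2n$. By (F1) and (F2), the upper bound is needed only in the first range.

\subsection{Lower bound for small arrays}

Here one game suffices. If the algorithm leaves too many cells empty near its reals, we finish with copies of one real, as in the $\Omega(\sqrt n)$ bound of~\cite{AABK}.

\begin{lemma}
If $\eps\le1$ and $\eps^2n$ is sufficiently large, every algorithm for $\OS[1+\eps,n]$ has competitive ratio $\Omega(\log^2(\eps^2n)/\eps)$.
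\end{lemma}

\begin{proof}
Play the game on $I=[0,1]$ without initial blocks, with
\[
\lambda=1,\qquad b=64,\qquad c=k=\lfloor\tfrac14\log_b(\eps^2n)\rfloor,\qquad M=\lceil6\eps n/k\rceil .
\]
Then $T\le\eps\sqrt n$ and $M\ge b^{k+1}$. The fresh blocks are the windows of size $T$ in the array, the last one padded with dummy cells. When a slot is named, we present its midpoint.

If the game lasts $n$ rounds, apply Lemma~\ref{lem:game}(b) with $\eta=1/6$. As $N+T\le3n$, the cost is at least $V\gtrsim nk/M\gtrsim k^2/\eps$.

Otherwise the load $N-t$ exceeds $6\eps n$ at some time. The used blocks then contain at least $4\eps n$ empty cells of the array. By symmetry, assume that half of these lie in blocks containing a real that is at most $1/2$. Present copies of $1$ until the end. At most $\eps n$ cells stay empty, so at least $\eps n/T$ of those blocks receive a $1$. The cost is at least $\eps n/(2T)\ge\sqrt n/2\gtrsim k^2/\eps$.
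\end{proof}

\subsection{Lower bound for large arrays}\label{sec:nested}

In a large array the algorithm can afford to lose a single game by leaving most cells empty. We therefore stack several games, so that the blocks of one are the cells of the next. The algorithm cannot waste half of its space at every level.

\paragraph{Nested slots.}
Let $G$ be the power of two in $[\log^2n,2\log^2n)$. Given powers of two $T_0,\dots,T_{K-1}\ge G$, put $S_0:=1$ and $S_{i+1}:=T_iS_i$. An \emph{$i$-window} is a window of size $S_i$. An \emph{$i$-slot} is an interval $[zG^3S_i,(z+1)G^3S_i)$ with $z$ an integer. The \emph{children} of an $(i+1)$-slot are the first $(1-1/G)T_i$ of the $i$-slots inside it. We present only midpoints of $0$-slots that descend from $K$-slots. Hence
\begin{equation}\label{eq:sep}
\text{for $1\le i\le K$, reals from different $i$-slots differ by at least $G^2S_i$.}
\end{equation}

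A real is \emph{rejected} if, for some $i$, it is placed in an $i$-window that already contains an accepted real from another $i$-slot. Otherwise it is \emph{accepted}. So the accepted reals in an $i$-window come from one $i$-slot, which \emph{owns} the window. The \emph{density} of an $i$-slot is the number of $i$-windows it owns, divided by $G^3$. To \emph{advance} a slot is to present reals from it until it owns one more window. A $0$-slot is advanced by presenting its midpoint until a copy is accepted.

An $(i+1)$-slot $J$ can play the game with $T=T_i$. The slots are its children, the cells are $i$-windows, and the used fresh blocks are the $(i+1)$-windows it acquires. When a child is named, we advance it. The opponent's move consists of the new $i$-window and the first accepted real in it. The game is suspended whenever $J$ acquires a window, and resumed when $J$ is next advanced.

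\begin{lemma}
If $2\le\gamma\le1+\log^2n$, every algorithm for $\OS[\gamma,n]$ has competitive ratio $\Omega(\log^2n/\gamma)$.
\end{lemma}

\begin{proof}
Let $K:=\lceil\log(8\gamma)\rceil$. For $0\le i<K$, let $\lambda_i:=1/(10(i+1)^2)$, let $b_i$ be the corresponding value of $b$, and put
\[
k_i:=\lfloor\lambda_i\log n/\log b_i\rfloor,\qquad T_i:=b_i^{2k_i}.
\]
Then $S_K\le n^{1/3}$. Scale the reals to $[0,R]$, where $R\in[2\gamma n,3\gamma n]$ is a multiple of $G^3S_K$. We must show that the scaled cost $Y$ is $\Omega(n\log^2n)$. Define
\[
A_K:=1,\qquad A_i:=A_{i+1}\cdot\frac{1+\lambda_i}{(1-\lambda_i)(1-1/G)},
\]
and note that $A_i\le2$ for all $i$.

Each $(i+1)$-slot is advanced by playing one game, with parameters $\lambda_i,k_i$, no initial blocks, and capacity $c=A_{i+1}G^3/(1-1/G)$. Since $K=O(\log\log n)$, the size conditions of the game and of Lemma~\ref{lem:game}(b) with $\eta=1/8$ hold. We repeatedly advance a $K$-slot in $[0,R]$ of least density, and stop after $n$ reals.

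We claim that an $i$-slot has density at most $A_i$ whenever an advance of it begins. For $i=K$ this holds because the $K$-windows meeting the array have total size at most $R$. If it holds for an $(i+1)$-slot, the load of its game is at most $A_{i+1}G^3T_i=cM$ before each round. So the game can continue, and Lemma~\ref{lem:game}(a) gives the claim for the children.

By~\eqref{eq:sep}, at most $Y/(G^2S_i)$ of the $i$-windows contain reals from two $i$-slots. So at most $KY/G^2\le Y/G$ reals are rejected. If at least $n/2$ are rejected, we are done.

Otherwise, let $N_i$ be the total size of the owned $i$-windows. Then $N_0\ge n/2$ and $N_K\le3\gamma n<2^KN_0$. Let $i$ be the first index with $N_{i+1}\le2N_i$. Then $N_i\ge2^in/2$. Sum Lemma~\ref{lem:game}(b), with $\eta=1/8$, over the games of the $(i+1)$-slots that have completed a round. Each of them has $N\ge T$, and their blocks are disjoint, so their variations add up to at most $Y$. Multiplying by $S_i$ gives
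\[
N_i\le N_{i+1}/4+3(\lambda_i/8)^{-C}\,Y/k_i^2 .
\]
Therefore $Y\gtrsim\lambda_i^Ck_i^2N_i\gtrsim2^i(i+1)^{-O(1)}n\log^2n\gtrsim n\log^2n$.
\end{proof}

\subsection{Upper bound for small arrays}

We combine the elementary trees of~\cite{APV} with the recursion on leftover space used in~\cite{AABK} to prove (F1). This completes the proof of Theorem~\ref{thm:sort}.

\begin{lemma}
If $\eps\le1$ and $h:=\log(\eps^2n)$ is sufficiently large, $\OS[1+\eps,n]$ has an $O(h^2/\eps)$-competitive algorithm.
\end{lemma}

\begin{proof}
Let $B=2^D$ be the largest power of two that is at most $\eps^2n/(4h)$. Cut the array into \emph{units} of $B$ cells, discarding fewer than $B$ cells.

Reals from an interval $J$ are stored as follows. A \emph{box} of depth $d\le D$ is a window of size $2^{D-d}$, labelled with one of the $2^d$ equal parts of $J$. A real goes into a new box of depth $D$ whose label contains it. A new box of depth $d\ge1$ is a free half of a box with the parent label; if no such half exists, we first create a new box with the parent label. A new box of depth $0$ is an unused unit. Each label has at most one box with a free half, so the units used for $J$ contain at most $DB/2$ empty cells. Charging consecutive reals to the smallest box containing both shows that the cost inside a unit is at most $D|J|$.

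Let $Q$ be the power of two in $[1/\eps,2/\eps)$. The algorithm has stages $i=0,\dots,\log Q$. Stage $i$ divides $[0,1]$ into $Q_i:=Q/2^i$ equal intervals and starts the above procedure afresh for each. The $m_i$ units still unused are split, in order, into at most $4Q_i$ groups of at most $\lceil m_i/(4Q_i)\rceil$ units. Each interval takes its units from a group of its own, from left to right, and claims another group when it needs one. If none is left, the next stage begins. At that time at most $Q_i$ groups have unused units, and each of them also has a used unit. So $m_{i+1}\le m_i/4$.

The last stage has a single interval, so it can fail only if all units are used. Then at most $QDB+B\le3\eps n/4$ cells are empty, which means that $n$ reals have already been placed.

Stage $i$ separates $O(Q_i)$ pairs of adjacent units, either by putting them in different groups or by using only one of them. So the array consists of $O(Q)$ runs of units, each unused or used by one interval in one stage. The cost is at most
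\[
O(Q)+\sum_im_i(D+1)/Q_i\lesssim Q+\frac{nD}{BQ}\lesssim h^2/\eps.\qedhere
\]
\end{proof}

\section{Online packing}\label{sec:pack}

\subsection{Lower bounds}

A sorting algorithm can put its variation wherever it likes. In a packing, a change of slope takes up room at the place where it occurs. This bounds the variation of every block by a multiple of its size, so the algorithm loses every game by leaving cells empty. We show that these losses add up over $\Theta(\log\log n)$ levels, while very few pieces are needed.

\begin{lemma}\label{lem:rowlower}
There is a constant $c_1>0$ such that every algorithm for \textsc{Strip-Packing} uses length more than $c_1L$ on some stream of $n$ horizontal parallelograms of height $1$, base $1/n$ and shear in $[0,1]$.
\end{lemma}

\begin{proof}
We follow~\cite{AABK} in viewing a packing as an array. A real $x\in[0,n]$ stands for the piece of shear $x/n$. If the midpoint of its left edge is placed at abscissa $\xi$, put $x$ in cell $p:=\lfloor n\xi\rfloor+1$. Two pieces with disjoint interiors satisfy $n|\xi-\xi'|\ge1+|x-x'|/2$. So they get distinct cells, and
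\begin{equation}\label{eq:lip}
|x-x'|\le2|p-p'| .
\end{equation}

Use the nested slots of Section~\ref{sec:nested}, with the same parameters at all levels:
\[
K:=\lceil8\log\log n\rceil,\quad\lambda:=\tfrac12,\quad b=128,\quad k:=\Bigl\lfloor\frac{\log n}{28K}\Bigr\rfloor,\quad T_i=T=b^{2k}.
\]
Then $S_K\le\sqrt n$. By~\eqref{eq:sep} and~\eqref{eq:lip}, no real is rejected. Let $\eta:=2^{-30}$ and $a:=\lfloor c_0k^2\rfloor$, where $c_0:=\eta(\eta/2)^C/42$.

\emph{Epochs.} An advance of an $(i+1)$-slot $J$ that begins at density $f$ belongs to \emph{epoch} $j:=\max\{5,\lfloor f/a\rfloor+1\}$ of $J$. The density of $J$ is at most $ja$ throughout epoch $j$. In this epoch $J$ does the following, pausing between its advances and abandoning the work when the epoch ends.
\begin{enumerate}
\item Advance each child until its density is at least $(j-5)a$. Call the windows of a child beyond its first $(j-5)aG^3$ its \emph{surplus}.
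\item Play a new game with capacity $c=7aG^3$ and two kinds of initial blocks. Each surplus window is a block with one cell, anchored at its first real. Each maximal empty window of size at least $S_i$ inside a window owned by $J$ is a block, anchored at any real in its parent window.

When a child is named, answer with one of its initial surplus windows, and its anchor, if one is still unused in this game. Otherwise advance the child.
\end{enumerate}
In epoch $5$, the first step is void and there are no initial blocks.

We will see that always $j\le G$. If $J$ has density $f$, the game has
\[
N=fG^3T-(1-1/G)T\cdot(j-5)aG^3\le6aG^3T\le cM,
\]
so it can continue. By Lemma~\ref{lem:game}(a), no child is named more than $22aG^3$ times. If the density of a child increases during the epoch, it reaches at most $(j-5)a+m/G^3$, where $m$ is the number of times the child is named. In particular, the density of a child never exceeds that of $J$ by more than $22a$. We will advance $K$-slots only up to density $Ka/2$. So all densities are at most $23Ka$, and indeed $j\le G$.

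By~\eqref{eq:lip}, a block of $s$ game cells has variation at most $6sS_i$, including the term for its anchor. Thus $V\le6NS_i$. As $\ell=G^3S_i$, Lemma~\ref{lem:game}(b) and the choice of $a$ give
\begin{equation}\label{eq:few}
t\le\eta(2N+T).
\end{equation}

\begin{claim}
Let $\varphi(f):=f\cdot2^{f/a}$. An $i$-slot of density $f$ has presented at most $2^{-i}G^3S_i\,\varphi(f)$ reals.
\end{claim}

\begin{proof}[Proof of Claim]
A $0$-slot has presented $G^3f$ reals. For the induction step, let $J$ have density $f$. It suffices to show that the densities $f'$ of its children satisfy $\sum\varphi(f')\le T\varphi(f)/2$. Group the children by the last epoch in which their density increased.

If epoch $5$ has any rounds, then $T\le N\le fG^3T$ in that epoch, so $t\le3\eta fG^3T$ by~\eqref{eq:few}. The children of this group have $f'\le22a$. They contribute at most $2^{22}t/G^3\le T\varphi(f)/8$.

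In an epoch $j>5$, \eqref{eq:few} gives $t\le13\eta aG^3T$. So at most $13\eta T$ children are named more than $aG^3$ times. This group contributes at most
\[
T\varphi((j-4)a)+13\eta T\varphi((j+17)a)\le\Bigl(\frac18+65\cdot2^{18}\eta\Bigr)T\varphi((j-1)a)\le\frac3{16}T\varphi((j-1)a).
\]
These bounds at least double from one epoch to the next, and $(j-1)a\le f$. So their sum is at most $\frac38T\varphi(f)$.
\end{proof}

Now advance every $K$-slot contained in $[0,n]$ to density $f^*:=\lfloor K/2\rfloor a$. By the claim, this takes at most $n2^{-K}\varphi(f^*)\le nKa2^{-K/2}\le n$ pieces, and we pad the stream to length $n$. The slots have total length at least $n/2$, so the $K$-windows they own have total size at least $f^*n/2$. Some occupied cell therefore has index at least $f^*n/2-S_K$. The packing has length at least $f^*/2-1\gtrsim Kk^2\gtrsim L$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:pack}]
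We use the covering argument of~\cite{AABK}. Fix $h>0$, and replace a piece of shear $\sigma$ in Lemma~\ref{lem:rowlower} by one of height $2h$, base $h/n$ and shear $2h\sigma$. The new pieces have diameter at most $4h$ and total area $2h^2$. Sorted by shear, they fit in a $3h\times2h$ box.

No algorithm can always keep these pieces inside a fixed family of axis-parallel rectangles of total area at most $c_1Lh^2$. To see this, cut the rectangles into rows of height $h$. Each piece crosses some row completely, and its part in that row is the original piece scaled by $h$. Concatenating the rows would give an algorithm contradicting Lemma~\ref{lem:rowlower}.

For (a) and (b), take $h=\delta/4$ with $\delta\le1$. The optimum is at most $1$, while the algorithm needs length $\Omega(L)$, or $\Omega(L)$ bins. For (c), take the square of area $c_1Lh^2$ centered at a corner of the first piece. The algorithm has perimeter $\Omega(h\sqrt L)$, and the optimum is at most $10h$. For (d), take $h=(c_1L)^{-1/2}$.
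\end{proof}

\subsection{An optimal algorithm for strip packing}

We again use elementary trees~\cite{APV}, with gaps between the subtrees as in~\cite{AABKKT}. In a binary tree of depth $\log n$, the gaps inflate the boxes by a factor of up to $\log n$. We give up the branching at about $\log\log n$ of the depths, which keeps the inflation at $O(\log n/\log\log n)$. This multiplies the demand for trees by $O(\log n)$, which is affordable if one box of each label is reserved in advance.

\begin{lemma}\label{lem:row}
Given $n$, one can pack online at most $n$ horizontal parallelograms of height $1$, shears in $[-1,1]$ and total base at most $1$ in a strip of length $O(L(n))$.
\end{lemma}

\begin{proof}
Represent a piece of shear $\sigma$ by its cross-section at height $1/2$ and by the value $x:=(\sigma+1)/2\in[0,1]$. Two pieces have disjoint interiors if the gap between their cross-sections is at least $|x-x'|$. A piece extends at most $1/2$ beyond its cross-section.

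Let $D:=\lceil\log n\rceil$ and $\tau:=\lceil D/\log D\rceil\ge4$. For $0\le d<D$, let $m_d:=1$ if $\tau$ divides $d$, and $m_d:=2$ otherwise. Define $\tau_D:=\tau$ and $\tau_d:=m_d\tau_{d+1}/2+1$. Then $\tau/2\le\tau_d\le2\tau$ for all $d$.

A \emph{box} of depth $d$ is a segment of the midline of length $\tau_d2^{-d}$, labelled with a dyadic interval $J\subseteq[0,1]$ of length $2^{-d}$. It is used in one of two ways. It may hold, at its center, one piece with $x\in J$ and base at most $2^{-d}$. Or it may provide $m_d$ places for boxes labelled with halves of $J$, with margins of at least $2^{-d}/4$ at its ends and $2^{-d}/2$ between two places. By induction, the pieces in a box are disjoint, and a piece of value $x$ has distance at least $|x-\operatorname{mid}(J)|$ from both ends of the box.

At the start we reserve one box for each label. The boxes of depth $d$ are laid out in increasing order with gaps $2^{-d}$, followed by a gap of $1$. This takes length $O(\tau D)$ in total.

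A piece of base $s$ requests a box whose label contains its value, at the largest depth $d\le D$ with $s\le2^{-d}$. The first request for a label receives the reserved box. A later request receives a free place in a box with the parent label, and if there is none, we first request such a box. Later requests of depth $0$ are served by appending a box at the right end.

Let $p(J)$ be the number of pieces that request label $J$, and let $e(J)$ be the number of unreserved boxes with this label. At depth $D$ we have $e(J)\le p(J)$. If $J$ has depth $d<D$ and halves $J',J''$, it receives $p(J)+\lceil(e(J')+e(J''))/m_d\rceil$ requests. The reserved box absorbs the rounding, so
\[
e(J)\le p(J)+(e(J')+e(J''))/m_d .
\]
Thus a piece of depth $d$ contributes at most $1/(m_0\cdots m_{d-1})\le2^{D/\tau+1-d}\le2D\cdot2^{-d}$ to $e([0,1])$. Since $2^{-d}\le2s+1/n$, we get $e([0,1])\le6D$. The total length is $O(\tau D)=O(L(n))$.
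\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:pack}]
We reduce to rectangles as in~\cite{AABKKT}. Let the pieces have total area $A$, maximum width $W$ and maximum height $H$. Enclose each piece in a horizontal parallelogram by (F3), and extend it until its height $h$ is a power of two. Let $w$ be its width rounded up to a power of two. If it is the $i$th piece, let $j$ be the least integer above a suitable constant with $n_j:=2^{2^j}\ge i$. The piece belongs to the class $(h,w,j)$.

Pack each class by Lemma~\ref{lem:row} with the bound $n_j$, scaled by $w$ horizontally and $h$ vertically. Start a new row whenever the total base would exceed $w$. A class of area $A'$ uses at most $1+2A'/(hw)$ rows, each of length $O(wL(n_j))$. Cover each row with $2w\times h$ rectangles that start at the multiples of $w$. Every piece lies in one of them, and we assign it to that rectangle. The rectangles are treated as separate containers, each placed when it is first used.

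The sums over $h$, $w$ and $j$ are geometric. So the rectangles have total area $O(L(n)(A+WH))$, widths $O(W)$ and heights at most $2H$. Their heights are at most $1$ if $H\le1$. Now apply (F4). For (a) we get length $O(L\cdot(A+W))$, and the optimum is at least $\max\{A,W\}$. For (c) we get perimeter $O(\sqrt L\,(\sqrt A+W+H))$, and the optimum is at least $\max\{\sqrt A,W,H\}$.

For (b), cover the strip packing from (a) with unit squares that start at the multiples of $1-\delta$. Each piece lies in one of them, and we use these squares as bins. Their number is $O(L\cdot(A+1))$, and the optimum is at least $\max\{A,1\}$.
\end{proof}

\end{document}
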